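\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{AbcTheorem}{Theorem}
\renewcommand{\theAbcTheorem}{\Alph{AbcTheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
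\renewcommand{\Re}{\operatorname{Re}}

\title[Smooth self-similar and self-affine measures]
{Smooth self-similar and self-affine measures without a spectral gap assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lindenstrauss and Varj\'u proved that a self-similar measure in dimension at
least three has a smooth density if its rotations have a spectral gap and its
contraction ratios are close to $1$. We remove the spectral gap assumption for
every symmetric set of rotations that generates a dense subgroup. The range of
contraction ratios that we obtain does not depend on the rotations, and it is
optimal up to a factor depending on the dimension. The result is a special case
of a theorem on self-affine measures, which also applies in the plane. For the
same sets of rotations, we prove power Fourier decay for all contraction ratios.
\end{abstract}

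\maketitle

\section{Introduction}

\subsection{Self-similar measures}

Let $\kappa_i(x)=A_ix+v_i$, $1\le i\le k$, be invertible affine maps of $\R^d$,
and let $p_1,\ldots,p_k$ be positive weights with sum $1$. We write
$p=\min p_i$. A probability measure $\nu$ on $\R^d$ is \emph{stationary} if
\[
\nu=\sum_{i=1}^k p_i\,(\kappa_i)_*\nu .
\]
For contractions there is exactly one such measure, the \emph{self-affine}
measure of the system. It is called \emph{self-similar} if
$A_i=\lambda_i\theta_i$ with $0<\lambda_i<1$ and $\theta_i$ orthogonal.

The basic example is the Bernoulli convolution, given by the maps
$\lambda x\pm1$ on the line. Erd\H os showed that it has a $C^n$ density for
almost every $\lambda$ in an interval $(\bar\lambda_n,1)$, see \cite{PSS}.
Whether this holds for every $\lambda$ close to $1$ is unknown. Lindenstrauss
and Varj\'u found that rotations in higher dimension can rule out exceptional
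parameters.

\begin{AbcTheorem}[{\cite[Theorem 1.3]{LV}}]\label{theorem:LV}
Let $d\ge3$, and let $\kappa_1,\ldots,\kappa_k$ be contracting similarities
without a common fixed point, with $\theta_i\in\SO(d)$. Suppose that the
operator $Tf(\sigma)=\sum p_if(\theta_i^{-1}\sigma)$ on $L^2(\SO(d))$ has a
spectral gap. Then for each $n$ there is $\bar\lambda<1$, depending on
$d,n,k,p$ and the gap, such that $\nu$ has an $n$ times differentiable density
whenever all $\lambda_i>\bar\lambda$.
\end{AbcTheorem}

The gap is known to exist when the rotations have algebraic entries and
generate a dense subgroup, by work of Bourgain and Gamburd \cite{BG} and of
Benoist and de Saxc\'e \cite{BdS}. It is an open problem whether density alone
suffices. Kittle and Kogler \cite{KK1} proved absolute continuity for a much
wider class of self-similar measures under a separation condition, which they
verify for algebraic parameters. In \cite{KK2} they obtained continuous
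densities for explicit algebraic Bernoulli convolutions. Jin and Sahlsten
\cite{JS} proved absolute continuity of projections of self-similar measures
with no assumption on the rotations other than density. These results do not
give differentiable densities.

Our first theorem gives the full conclusion of Theorem \ref{theorem:LV} with no
spectral, separation or arithmetic hypothesis, when the set of rotations is
\emph{symmetric}, that is, closed under inversion. No symmetry is asked of the
weights, the ratios or the translations.

\begin{thm}\label{theorem:selfsimilar}
For every $d\ge3$ there is $c>0$ such that the following holds. Let
$\kappa_1,\ldots,\kappa_k$ be contracting similarities of $\R^d$ without a
common fixed point. Suppose that $\{\theta_1,\ldots,\theta_k\}$ is symmetric
and generates a dense subgroup of $\SO(d)$. If $n\ge0$ is an integer and
\[
\lambda_i\ge1-\frac{cp}{n+1}\qquad\text{for all }i,
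\]
then the self-similar measure has a density of class $C^n$.
\end{thm}

The threshold is the same for all rotations, so it improves on Theorem
\ref{theorem:LV} also for symmetric sets that do have a spectral gap. It is
optimal up to the value of $c$. To see this, let $\theta_1,\theta_2$ generate a
dense subgroup, let $p\le1/5$ and let $|x_0|=1$. Give weight $p$ to each of the
four maps $\lambda\theta_i^{\pm1}x$ and weight $1-4p$ to
$\lambda x+(1-\lambda)x_0$. Then $\nu$ is supported in the closed unit ball, and
$\nu(B(x_0,3\lambda^j))\ge(1-4p)^j$. A $C^n$ density vanishes to order $n$ at
$x_0$, so it can exist only if $1-4p\le\lambda^{n+d}$. This forces
$1-\lambda\le9p/(n+d)$.

\subsection{Self-affine measures}

Symmetry serves only to produce a translation in the group generated by the
maps, and the maps need not be similarities. We call a finite subset of
$\GL_d(\R)$ \emph{admissible} if the group it generates acts irreducibly on
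$\R^d$ and is not virtually solvable. The following is our main result.

\begin{thm}\label{theorem:affine}
For every $d\ge2$ there is $c>0$ such that the following holds. Let
$\kappa_1,\ldots,\kappa_k$ be affine maps of $\R^d$ whose linear parts form an
admissible set. Suppose that some product of at most $L$ of the maps
$\kappa_i^{\pm1}$ is a non-zero translation. If $n\ge0$ is an integer and
\[
\|A_i\|,\ \|A_i^{-1}\|\le1+\frac{cp}{L^2(n+1)}\qquad\text{for all }i,
\]
then every stationary probability measure has a density of class $C^n$.
\end{thm}

The theorem includes systems that contract only on average. Applied to the four
maps $A_ix\pm v$, with $L=2$, it answers the question about Bernoulli
convolutions in a non-commutative setting.

\begin{cor}\label{corollary:Bernoulli}
For every $d\ge2$ there is $c>0$ such that the following holds. Let
$\{A_1,A_2\}$ be admissible, with $\|A_i\|<1$ and $\|A_i^{-1}\|\le1+c/(n+1)$.
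Let $B_1,B_2,\ldots\in\{A_1,A_2\}$ and the signs below be independent and
uniformly distributed. Then for every $v\neq0$, the law of
\[
\sum_{j=0}^\infty\pm B_1\cdots B_jv
\]
has a density of class $C^n$.
\end{cor}

Theorem \ref{theorem:affine} falls short of removing the spectral gap
assumption from Theorem \ref{theorem:LV} for all dense rotations. For
similarities without a common fixed point, a translation exists as soon as the
map $\kappa\mapsto\theta(\kappa)$ fails to be injective on the group that they
generate, see Section \ref{section:smooth}. This happens, for example, if one of
the rotations has finite order, or if two distinct maps have the same rotation.
Our method says nothing when this map is injective. That case includes rotations
that freely generate a free group, and we leave it open.

\subsection{Fourier decay}

Far from the isometries, $\nu$ may be singular, but one can still ask whether
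its Fourier transform decays like a power. Li and Sahlsten \cite{LS} studied
Fourier decay of self-affine measures with proximal linear parts, a condition
that excludes similarities. For self-similar measures with dense rotations, the
question and its connection with the spectral gap problem are discussed in
\cite[Section 4]{Sah}. We answer it for symmetric sets of rotations.

\begin{thm}\label{theorem:decay}
Let $\kappa_1,\ldots,\kappa_k$ be contracting similarities whose linear parts
form an admissible set. Suppose that the semigroup they generate contains two
distinct maps with the same linear part. Then there are $C,\delta>0$ such that
\[
|\wh\nu(\xi)|\le C(1+|\xi|)^{-\delta}\qquad\text{for all }\xi\in\R^d.
\]
In particular, this holds for all weights and all contraction ratios if
$d\ge3$, there is no common fixed point, and the rotations form a symmetric set
that generates a dense subgroup of $\SO(d)$.
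\end{thm}

\subsection{Some ideas of the proofs}

As in \cite{LV}, we study almost invariant vectors on the Fourier side. We do
not use the Bourgain--Gamburd method, and we prove nothing about $T$. If $\nu$
is not smooth, then a weighted version of $|\wh\nu|^2$ yields a probability
measure $m$ on large frequencies that is almost invariant under the linear
parts. A translation by $u$ in the group forces $\langle\xi,u\rangle$ to be
close to an integer for $m$-most $\xi$. We show that there is no such $m$.

To this end we construct a polynomial $y$ in the traces of the matrices, which
has two expressions: one with integer coefficients and one with small rational
coefficients. Comparing them suggests that $\langle\xi,y^ju\rangle$ gets closer
to the integers as $j$ grows. If that is so for all $j$, then $\xi$ is bounded,
because $0<|y|<1$. The element $y$ comes from an almost law of the unitary
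group \cite{Tho}. The idea of drawing arithmetic consequences from almost laws
is due to Chen, Hurtado and Lee \cite{CHL}, who used it to reprove Breuillard's
height gap theorem \cite{Bre}.

The comparison fails for a small set of $\xi$ at each step, and the number of
steps is unbounded. We therefore look at the first step $\tau(\xi)$ at which it
fails. We show that if $0<\tau(\xi)<\infty$, then three quarters of the
neighbours of $\xi$ under a fixed symmetric random walk fail strictly earlier.
For an almost invariant measure, this can happen only on a small set. The model
for this part is Shalom's proof of relative property (T) for
$\SL_2(\Z[t])\ltimes\Z[t]^2$ in \cite{Sha}.

\subsection{Organization of the paper}

Section \ref{section:notation} contains the statement of an inequality, Theorem
\ref{theorem:technical}, from which all the above results follow. We construct
$y$ in Section \ref{section:ring} and study $\tau$ in Section
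\ref{section:characters}. Both sections deal with generic matrices, and this is
why our constants depend only on $d$. We prove the inequality in Section
\ref{section:technical}. Sections \ref{section:smooth} and \ref{section:decay}
give the applications.

\section{Notation}\label{section:notation}

We write $\T=\R/\Z$, and $\|t\|_\T$ for the distance from $t$ to the nearest
integer. We put $e(t)=e^{-2\pi it}$ and
$\wh\nu(\xi)=\int e(\langle\xi,x\rangle)\,d\nu(x)$. Stationarity then reads
\begin{equation}\label{equation:stationary}
\wh\nu(\xi)=\sum_ip_i\,e(\langle\xi,v_i\rangle)\,\wh\nu(A_i^{\top}\xi).
\end{equation}
For a measure $m$ on $\R^d$ and $A\in\GL_d(\R)$, we denote by $m^A$ the image of
$m$ under $\xi\mapsto A^\top\xi$. We write
$\|m_1-m_2\|_\TV=\sup_E|m_1(E)-m_2(E)|$.

\begin{thm}\label{theorem:technical}
For every $d\ge2$ there are $C,\e_0>0$ such that the following holds. Let
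$S\subset\GL_d(\R)$ be admissible, with $\|A\|\|A^{-1}\|\le1+\e_0$ for all
$A\in S$, and let $u\in\R^d$ be non-zero. Then there is $R=R(S,u)$ such that
every probability measure $m$ on $\R^d$ satisfies
\[
m(\{|\xi|>R\})\le C\Big(\max_{A\in S}\|m^A-m\|_\TV
+\int\|\langle\xi,u\rangle\|_\T\,dm(\xi)\Big).
\]
\end{thm}

All the dependence on $S$ and $u$ is in the radius $R$. It affects the size of
the density in Theorem \ref{theorem:affine}, but not its smoothness.

The letter $C$ denotes a constant whose value may change from line to line.
Unless we say otherwise, it depends only on $d$, or on the integer $q$ in
Sections \ref{section:ring} and \ref{section:characters}.

\section{A ring of matrix functions}\label{section:ring}

Fix an integer $q\ge2$, and put $D=q^2$ and $X=\SL_q(\C)^D$. A \emph{word} is an
element of the free group on $x_1,\ldots,x_D$. We regard it as a matrix valued
function on $X$.

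Let $\cO$ be the algebra of polynomial functions on $X$ that are invariant under
simultaneous conjugation. We use two standard facts. First, $\cO$ is generated
by the traces of finitely many words \cite{Pro}. Since $X$ and the traces are
defined over $\Q$, the trace of any word is a polynomial with rational
coefficients in these generators. Second, every algebra homomorphism
$\cO\to\C$ is evaluation at a point of $X$. This is the surjectivity of the
quotient map for a reductive group \cite[Chapter 1, \S2]{MFK}.

\subsection{An almost law}

\begin{AbcTheorem}[{\cite[Corollary 1.2]{Tho}}]\label{theorem:Thom}
For every $q$ and $\e>0$, there is a non-trivial element $W$ of the free group
of rank two such that $\|W(a,b)-1\|\le\e$ for all unitary $q\times q$ matrices
$a,b$.
\end{AbcTheorem}

We fix such a word $W=W(x_1,x_2)$ for $\e=1/(8q)$, and put $f=q-\Tr W$. Then
$|f|\le1/8$ on $\SU(q)^D$.

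\begin{lem}\label{lemma:B}
There are a number $\Lambda>1$ and a finite set of words $\cB=\cB^{-1}$ with the
following properties. The set $\cB$ contains $W$, and the traces of its elements
generate $\cO$. If $x\in X$ and all eigenvalues of $b(x)$, $b\in\cB$, have
modulus at most $\Lambda$, then $|f(x)|\le1/4$.
\end{lem}

\begin{proof}
We show that the set of words of length at most $j$ and $\Lambda=1+1/j$ have
these properties for some large $j$. Otherwise there are counterexamples
$x^{(j)}$ to the last property for all large $j$. The generators of $\cO$ are
bounded along this sequence. Hence, along a subsequence, evaluation at $x^{(j)}$
converges to a homomorphism $\cO\to\C$, which is evaluation at some $x\in X$.
We have $|f(x)|\ge1/4$, and $|\Tr b(x)|\le q$ for every word $b$.

Passing to the semisimplification does not change traces, so we may assume that
the group generated by $x$ spans a semisimple algebra. The trace form is
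non-degenerate on this algebra, so the group is bounded. It is therefore
conjugate to a subgroup of $\SU(q)$, and $|f(x)|\le1/8$. This is a
contradiction.
\end{proof}

\subsection{Words in general position}

Put $J=q|\cB|$ and $M=4JD$, and define
\[
\alpha_s=x_1x_2^sx_3^{s^2}\cdots x_D^{s^{D-1}},\qquad1\le s\le M.
\]
A \emph{frame} is a family $(\alpha_s)_{s\in I}$ or $(\alpha_s^{-1})_{s\in I}$,
where $I\subset\{1,\ldots,M\}$ has $D$ elements. The \emph{Gram determinant} of
a frame $(a_s)$ is $\det(\Tr(a_sa_t))_{s,t\in I}\in\cO$. It is non-zero at $x$
precisely when the matrices $a_s(x)$ form a basis of $M_q(\C)$.

\begin{lem}\label{lemma:generic}
Let $G<\SL_q(\C)$ be a connected semisimple algebraic subgroup that acts
irreducibly. Then neither $f$ nor any Gram determinant vanishes identically
on $G^D$.
\end{lem}

\begin{proof}
A maximal compact subgroup of $G$ contains a free pair $a,b$. The matrix
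$W(a,b)\neq1$ is conjugate to a unitary matrix, so its trace is not $q$.

The differential at the identity of the map $G^D\to G^D$,
$x\mapsto(\alpha_s(x))_{s\in I}$, is given by the Vandermonde matrix
$(s^{j-1})$. Hence this map is dominant, and so is the corresponding map for the
inverses. By Burnside's theorem, the tuples that are bases of $M_q(\C)$ form a
non-empty Zariski open subset of $G^D$. This proves the claim.
\end{proof}

\subsection{Adjoining eigenvalues}

Let $\widetilde X$ be the set of pairs $(x,z)$, where $x\in X$ and
$z=(z_{b,i})_{b\in\cB,\,1\le i\le q}$ satisfies
\[
\det(t-b(x))=\prod_{i=1}^q(t-z_{b,i})\qquad\text{for all }b\in\cB.
\]
This is an algebraic set defined over $\Q$. We write $\Z[z]$, $\Q[z]$ and
$\C[z]$ for the rings of functions on $\widetilde X$ generated by the $z_{b,i}$.
The trace of every word lies in $\Q[z]$, and $f=q-\sum_iz_{W,i}\in\Z[z]$.

Choose a positive multiple $Q$ of $q!$ such that $Q\phi\in\Z[z]$ whenever $\phi$
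is a Gram determinant or one of
\begin{equation}\label{equation:traces}
\Tr(\alpha_i),\quad\Tr(\alpha_i\alpha_j),\quad
\Tr(x_l^{\pm1}\alpha_i\alpha_j)\qquad(1\le i,j,l\le D).
\end{equation}
Let $\Delta=Q\prod_\phi(Q\phi)\in\Z[z]$, where $\phi$ runs through the Gram
determinants. We define
\[
\cR=\Z[z,\Delta^{-1}],\qquad\cA=\cR\alpha_1\oplus\ldots\oplus\cR\alpha_D,
\]
which consist of scalar and matrix valued functions, respectively, on the part
of $\widetilde X$ where $\Delta\neq0$.

In $\cR$, the integer $Q$ and all Gram determinants are units, and $\cR$
contains the traces \eqref{equation:traces}. By Cramer's rule, a matrix valued
function $Y$ lies in $\cA$ if and only if $\Tr(Y\alpha_j)\in\cR$ for all
$j\le D$. Thus $1\in\cA$ and $x_l^{\pm1}\cA\subset\cA$. It follows that $\cA$ is
the $\cR$-algebra spanned by all words, and that $\Tr(\cA)\subset\cR$.

Each frame $(a_s)$ has a dual basis $(a_s^*)$ in $\cA$ with respect to the trace
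form, and
\begin{equation}\label{equation:dual}
\sum_{s\in I}a_sYa_s^*=\Tr(Y)\cdot1\qquad\text{for all }Y\in\cA.
\end{equation}
Indeed, at each point the left side does not depend on the basis of $M_q(\C)$,
and the identity is clear for the matrix units.

\begin{lem}\label{lemma:y}
There is an integer $k_1\ge1$ such that $y:=\Delta f^{k_1}\in\Z[z]$ can also be
written as a finite sum $y=\sum c_PP$ over monomials $P$ in $z$, with
\begin{equation}\label{equation:small}
c_P\in\Q\qquad\text{and}\qquad\sum|c_P|\Lambda^{\deg P}\le\frac12.
\end{equation}
\end{lem}

\begin{proof}
For $\phi\in\C[z]$, let $|\phi|_\Lambda$ be the infimum of
$\sum|c_P|\Lambda^{\deg P}$ over all expressions $\phi=\sum c_PP$ with complex
coefficients. This is a submultiplicative seminorm. Consider a multiplicative
functional $\psi$ on the associated Banach algebra. Its restriction to $\cO$ is
evaluation at some $x\in X$, and the numbers $\psi(z_{b,i})$ are the eigenvalues
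of $b(x)$. They have modulus at most $\Lambda$, so $|\psi(f)|\le1/4$ by Lemma
\ref{lemma:B}. Gelfand's spectral radius formula gives $|f^j|_\Lambda\to0$.
Hence $|\Delta f^{k_1}|_\Lambda<1/2$ for some $k_1$.

The polynomials of bounded degree that represent $y$ form an affine space
defined over $\Q$. We may therefore replace the coefficients by their real
parts, and then by a nearby rational point of this space.
\end{proof}

We fix this $y$ from now on. Note that it is a polynomial with rational
coefficients in traces of words.

\section{Characters and their first failure time}\label{section:characters}

A \emph{monomial} now means a formal product $P=P_0\Delta^{-j}$, where $P_0$ is
a monomial in $z$ and $j\ge0$. Its weight is
\[
w(P)=\Lambda^{\deg P_0}K^j,\qquad\text{where }K=2(q+q\Lambda)^{k_1}.
\]
For $r\in\cR$, let $\|r\|$ be the infimum of $\sum|n_P|w(P)$ over all
expressions $r=\sum n_PP$ with \emph{integer} coefficients. This is subadditive
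and submultiplicative, and $\|f^{k_1}\|\le K/2$.

A \emph{character} is an additive homomorphism $\chi:\cA\to\T$. We measure its
size by
\[
N(\chi)=\sup\Big\{\frac{\|\chi(P\alpha_i)\|_\T}{w(P)}:
P\text{ a monomial},\ 1\le i\le D\Big\}.
\]
The supremum is attained, since only finitely many monomials have weight below
any given bound. For $Y\in\cA$, we write $\chi Y$ for the character
$Y'\mapsto\chi(YY')$. This makes the characters a right $\cA$-module. The
function $N$ is subadditive, and
\begin{equation}\label{equation:Lipschitz}
N(\chi r)\le\|r\|N(\chi),\qquad N(\chi Y)\le C_YN(\chi)
\end{equation}
for $r\in\cR$ and $Y\in\cA$, with $C_Y$ independent of $\chi$. The second bound
follows by expanding each $Y\alpha_i$ in the basis $\alpha_1,\ldots,\alpha_D$.
We fix such a constant $C_y\ge1$ for $y$.

\begin{prp}\label{proposition:descent}
There are $\e_1>0$ and a symmetric, finitely supported probability measure
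$\beta$ on words, both depending only on $q$, with the following property.
Define
\[
\tau(\chi)=\inf\{j\ge0:N(\chi y^j)>2^{-j}\e_1\}\in\{0,1,\ldots,\infty\}.
\]
If $0<\tau(\chi)<\infty$, then
\[
\beta(\{\gamma:\tau(\chi\gamma)<\tau(\chi)\})\ge3/4.
\]
\end{prp}

The proof has two parts. We first show that if multiplication by a high power of
an eigenvalue expands $\chi$ as much as possible, then most words expand $\chi$.
We then show that multiplication by $y$ can fail to contract a small character
only when such an eigenvalue is present.

\subsection{Expansion}

\begin{lem}\label{lemma:expansion}
There are an integer $E\ge1$ and a symmetric, finitely supported probability
measure $\beta$ on words such that the following holds. If $\chi$ is a character
and $N(\chi\zeta^E)\ge\Lambda^EN(\chi)$ for some $\zeta\in\{z_{b,i}\}$, then
\[
\beta(\{\gamma:N(\chi\gamma)\ge2C_yN(\chi)\})\ge3/4.
\]
\end{lem}

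\begin{proof}
Let $l\ge q$ be a large integer, and put $E=lq^2$. The constants in this proof
do not depend on $l$.

For a word $h$, write $t_i(h)=\Tr(h\alpha_i)$, so that
$h=\sum_{i\le D}t_i(h)\alpha_i^*$. Let $\sigma_j(h)$ be the $j$th elementary
symmetric function of the eigenvalues of $h$. Since $q!$ is a unit in $\cR$,
Newton's identities show that $\sigma_j(h)$ is a form of degree $j$ in
$t_1(h),\ldots,t_D(h)$, whose coefficients lie in $\cR$ and do not depend
on $h$.

For $b\in\cB$, the Cayley--Hamilton theorem and Newton's interpolation formula
give
\[
b^l=\sum_{j=0}^{q-1}H_{l-j}(z_{b,1},\ldots,z_{b,j+1})\prod_{i=1}^j(b-z_{b,i}),
\]
where $H_{l-j}$ is the sum of all monomials of degree $l-j$ in its arguments.
Therefore $\|t_i(b^l)\|\le Cl^q\Lambda^l$.

Suppose that $\zeta$ is an eigenvalue of $b\in\cB$. The characteristic equation
of $b^l$ gives
\[
\zeta^{lq}=\sum_{j=1}^q(-1)^{j+1}\sigma_j(b^l)\zeta^{l(q-j)}
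=\sum_{i=1}^Dr_i\,t_i(b^l),
\qquad\|r_i\|\le Cl^C\Lambda^{l(q-1)}.
\]
We raise this to the power $q$, and multiply by $1=\sigma_q(b_1^l)$ for every
$b_1\in\cB\setminus\{b\}$. Let $h_1,\ldots,h_J$ be any list in which the $l$th
power of each element of $\cB$ occurs $q$ times. We obtain
\[
\zeta^E=\sum_{\mathbf i\in\{1,\ldots,D\}^J}r_{\mathbf i}\,
t_{i_1}(h_1)\cdots t_{i_J}(h_J),
\qquad\|r_{\mathbf i}\|\le Cl^C\Lambda^{E-lq}.
\]
By the hypothesis and \eqref{equation:Lipschitz}, there is $\mathbf i$ such
that, with $T_j=t_{i_j}(h_j)$,
\begin{equation}\label{equation:central}
N(\chi T_1\cdots T_J)\ge C^{-1}l^{-C}\Lambda^{lq}N(\chi).
\end{equation}

We now replace the scalars $T_j$ by words. Let $\psi$ be any character. By
\eqref{equation:dual} with $Y=h_j\alpha_{i_j}$ and by
\eqref{equation:Lipschitz}, every frame $(a_s)$ satisfies
\[
N(\psi T_j)\le\sum_{s\in I}N(\psi a_sh_j\,\alpha_{i_j}a_s^*)
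\le C\max_{s\in I}N(\psi a_sh_j).
\]
Hence
\begin{equation}\label{equation:most}
N(\psi\alpha_sh_j)\ge C^{-1}N(\psi T_j)
\end{equation}
for all but fewer than $D$ values of $s\le M$. The same is true with
$\alpha_s^{-1}$ in place of $\alpha_s$.

Fix one list $h_1,\ldots,h_J$. Let $s_1,\ldots,s_{J+1}$ be independent and
uniform in $\{1,\ldots,M\}$, and put
\[
\gamma=\alpha_{s_1}h_1\alpha_{s_2}h_2\cdots\alpha_{s_J}h_J\alpha_{s_{J+1}}.
\]
For $j=1,\ldots,J$, we apply \eqref{equation:most} with $s=s_j$ to
\[
\psi=\chi\,\alpha_{s_1}h_1\cdots\alpha_{s_{j-1}}h_{j-1}\,T_{j+1}\cdots T_J,
\]
which is independent of $s_j$. All $J$ inequalities hold with probability at
least $1-JD/M=3/4$. The last factor $\alpha_{s_{J+1}}$ changes $N$ by a bounded
factor, by \eqref{equation:Lipschitz}. Together with \eqref{equation:central},
this shows that
\[
N(\chi\gamma)\ge C^{-1}l^{-C}\Lambda^{lq}N(\chi)
\]
with probability at least $3/4$.

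Since $\cB=\cB^{-1}$, the word $\gamma^{-1}$ has the same form, with the words
$\alpha_s^{-1}$ and the list $h_J^{-1},\ldots,h_1^{-1}$. So the same estimate
holds for $\gamma^{-1}$. We take $l$ large, and let $\beta$ be the average of
the laws of $\gamma$ and $\gamma^{-1}$.
\end{proof}

\subsection{Contraction}

\begin{lem}\label{lemma:contraction}
For every $E\ge1$ there is $\e_1>0$ such that the following holds. If
$N(\chi)\le\e_1$ and $N(\chi y)>N(\chi)/2$, then
$N(\chi y\zeta^E)\ge\Lambda^EN(\chi y)$ for some $\zeta\in\{z_{b,i}\}$.
\end{lem}

\begin{proof}
Let $N(\chi y)$ be attained at $P\alpha_i$. Then
\begin{equation}\label{equation:attained}
\|\chi(yP\alpha_i)\|_\T=w(P)N(\chi y)>w(P)N(\chi)/2.
\end{equation}
If $P=P'\Delta^{-1}$ for a monomial $P'$, then $yP=f^{k_1}P'$, and the left side
is at most $(K/2)w(P')N(\chi)=w(P)N(\chi)/2$. This is impossible, so $P$ is a
monomial in $z$ alone.

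We claim that $w(P)N(\chi)\ge c_0$ for some $c_0>0$ depending only on $q$. By
Lemma \ref{lemma:y}, there are monomials $P_j$ such that
\[
y=\sum n_jP_j=\sum c_jP_j,\qquad n_j\in\Z,\quad c_j\in\Q,\quad
\sum|c_j|w(P_j)\le1/2.
\]
Let $Q_1$ be a common denominator of the $c_j$, and let $t_j\in[-1/2,1/2]$
represent $\chi(P_jP\alpha_i)$. Then $|t_j|\le w(P_j)w(P)N(\chi)$. As
$\sum Q_1(n_j-c_j)P_j=0$, the number $\sum Q_1(n_j-c_j)t_j$ is an integer. If
$w(P)N(\chi)<c_0$ and $c_0$ is small enough, this integer is $0$. In that case
\[
\|\chi(yP\alpha_i)\|_\T\le\Big|\sum n_jt_j\Big|=\Big|\sum c_jt_j\Big|
\le w(P)N(\chi)/2,
\]
contrary to \eqref{equation:attained}. This proves the claim.

Thus $\Lambda^{\deg P}\ge c_0/\e_1$. If $\e_1$ is small enough, then
$P=\zeta^EP'$ for some $\zeta\in\{z_{b,i}\}$ and some monomial $P'$. Hence
\[
N(\chi y\zeta^E)\ge\frac{\|\chi(yP\alpha_i)\|_\T}{w(P')}=\Lambda^EN(\chi y).
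\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{proposition:descent}}

Take $E$ and $\beta$ from Lemma \ref{lemma:expansion}, and then $\e_1$ from
Lemma \ref{lemma:contraction}. Suppose that $j=\tau(\chi)$ is positive and
finite. Then Lemma \ref{lemma:contraction} applies to $\chi y^{j-1}$, and so
Lemma \ref{lemma:expansion} applies to $\chi y^j$. Recall that $y$ is a scalar.
For a set of $\gamma$ of $\beta$-measure at least $3/4$, we get
\[
N(\chi\gamma y^{j-1})\ge C_y^{-1}N(\chi y^j\gamma)\ge2N(\chi y^j)
>2^{-(j-1)}\e_1.
\]
For these $\gamma$ we have $\tau(\chi\gamma)\le j-1$. \qed

\section{Almost invariant measures on frequency space}\label{section:technical}

In this section we prove Theorem \ref{theorem:technical}. Let $\Gamma$ be the
group generated by $S$. The \emph{length} of an element of $\Gamma$ is taken
with respect to $S\cup S^{-1}$. By irreducibility, the images of any non-zero
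vector under the elements of length less than $d$ span $\R^d$.

\subsection{Specializing the generic matrices}

\begin{lem}\label{lemma:specialize}
There are an integer $2\le q\le d$, a decomposition $\C^d=\bigoplus_jV_j$ into
subspaces of dimension $q$, and elements $g_1,\ldots,g_D\in\Gamma$ of length at
most $C$, with the following properties. The $g_i$ preserve each $V_j$. After a
choice of basis, their restrictions to $V_j$ form a point $x^{(j)}\in X$, and
$y(x^{(j)})\neq0$.
\end{lem}

\begin{proof}
Let $H$ be the Zariski closure of $\Gamma$ in $\GL_d(\C)$, let $H^0$ be its
identity component, and put $G=[H^0,H^0]$. The group $H$ acts completely
reducibly on $\C^d$. By Clifford's theorem, so do $H^0$ and $G$. Thus $H^0$ is
reductive, and $G$ is connected and semisimple. It is non-trivial, because
$\Gamma$ is not virtually solvable.

The sum of all irreducible $G$-subspaces of a given dimension is invariant under
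$\Gamma$ and under complex conjugation. Hence $\C^d$ is a direct sum of
irreducible $G$-subspaces $V_j$ of a single dimension $q$. Since $G$ is perfect
and non-trivial, we have $q\ge2$, and $G$ acts on each $V_j$ with determinant
$1$. By Lemma \ref{lemma:generic} and the irreducibility of the variety $G^D$,
the function
\[
\Phi(g_1,\ldots,g_D)=\prod_jy(g_1|_{V_j},\ldots,g_D|_{V_j})
\]
is not identically zero on $G^D$.

We have $H=H^0F$ for a finite subgroup $F$, see \cite[Lemme 5.11]{BS}. By
Jordan's theorem, $F$ has an abelian normal subgroup $F_0$ whose index divides
an integer $l$ depending only on $d$. The $l$th power of any element of $H$ lies
in $H^0F_0$, and this group is abelian modulo $H^0$. Therefore the word
\[
\omega(a_1,a_2,a_3,a_4)=[[a_1^l,a_2^l],[a_3^l,a_4^l]]
\]
maps $H^4$ into $G$. By a theorem of Borel \cite{Bor}, a non-trivial word map on
a connected semisimple group is dominant. So if we substitute $\omega$ for each
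argument of $\Phi$, we obtain a non-zero function on $H^{4D}$, and hence on
$\Gamma^{4D}$. It is a polynomial of degree at most $C$ in the entries of the
$4D$ matrices and their inverses.

Such polynomials form a translation invariant space $\cP$ of functions on
$\Gamma^{4D}$, whose dimension is bounded in terms of $d$. Let $\cP_r$ be the
subspace of those that vanish on all tuples of elements of length at most $r$.
If $\cP_r=\cP_{r+1}$, then $\cP_r$ is translation invariant, and so it is zero.
Hence $\cP_r=0$ for $r=\dim\cP$. Our function is thus non-zero at a tuple of
bounded length, and we let the $g_i$ be the corresponding values of $\omega$.
\end{proof}

We use the objects of Sections \ref{section:ring} and \ref{section:characters}
for this $q$. For $Y\in\cA$, let $\pi(Y)$ be the average of $Y$ over all
permutations of $z_{b,1},\ldots,z_{b,q}$, taken independently for each $b$. By
the theorem on symmetric polynomials, $\pi(Y)$ is a linear combination of words
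whose coefficients are rational polynomials in $\Delta^{-1}$ and traces of
words. We put
\[
\overline Y=\bigoplus_j\pi(Y)(x^{(j)})\in M_d(\C).
\]
This map is additive. If $\gamma$ is a word, then
$\overline\gamma=\gamma(g_1,\ldots,g_D)\in\Gamma$ and
$\overline{\gamma Y}=\overline\gamma\,\overline Y$. We also have
$\overline{y^j}=\overline y^{\,j}$.

For $b\in\cB$, the matrix $\overline b$ has determinant $1$ and bounded length.
So $\|\overline b\|\le\|\overline b\|\|\overline b^{-1}\|\le(1+\e_0)^C\le\Lambda$,
if we choose $\e_0$ small enough. By \eqref{equation:small} and Lemma
\ref{lemma:specialize},
\begin{equation}\label{equation:ybar}
\overline y\text{ is invertible and has spectral radius at most }1/2.
\end{equation}

\subsection{Clearing the traces}

The hypothesis of Theorem \ref{theorem:technical} controls only integer
combinations of the vectors $gu$, $g\in\Gamma$. To absorb traces into such
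combinations, we use a property of the Capelli polynomial that goes back to
Razmyslov. Let $\cE=\{P\alpha_i:w(P)\le1/\e_1,\ i\le D\}$. This finite set
depends only on $q$.

\begin{lem}\label{lemma:Capelli}
There is a non-zero $u'\in\R^d$ such that $\overline y^{\,j}u'\in\R^d$ for all
$j\ge0$, and such that for each $Y\in\cE$, the vector $\overline Yu'$ is a sum
of at most $C$ vectors $\pm gu$ with $g\in\Gamma$ of length at most $C$.
\end{lem}

\begin{proof}
Consider
\[
\Omega(a_1,\ldots,a_D;b_0,\ldots,b_D)
=\sum_{\sigma}\operatorname{sgn}(\sigma)\,
b_0a_{\sigma(1)}b_1\cdots a_{\sigma(D)}b_D,
\]
where $\sigma$ runs through the permutations of $\{1,\ldots,D\}$. It does not
vanish identically on $M_q(\C)$. Indeed, if the $a_s$ are the $D$ matrix units,
we can choose matrix units $b_s$ for which only the identity permutation
contributes. It is alternating and multilinear in the $a_s$, and left
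multiplication by $h$ on $M_q(\C)$ has trace $q\Tr(h)$. Hence
\[
q\Tr(h)\,\Omega(a_1,\ldots,a_D;\mathbf b)
=\sum_{s=1}^D\Omega(a_1,\ldots,ha_s,\ldots,a_D;\mathbf b).
\]
So the $\Q$-span of the values of $\Omega$ on words is closed under left
multiplication by words and by traces of words. It consists of rational
combinations of words.

Let $\Omega_0$ be any of the finitely many values of $\Omega$ with all arguments
in $\{\alpha_1,\ldots,\alpha_D\}$. By the above, there are positive integers
$Q_2,l$ depending only on $q$ such that $\pi(Y)\,Q_2\Delta^l\Omega_0$ is an
integer combination of words for all $Y\in\cE$ and all $\Omega_0$. These
combinations depend only on $q$. Also, $y^jQ_2\Delta^l\Omega_0$ is a rational
combination of words for all $j\ge0$.

The matrices $\alpha_1(x^{(1)}),\ldots,\alpha_D(x^{(1)})$ form a basis of
$M_q(\C)$. By multilinearity, we can choose $\Omega_0$ with
$\overline{\Omega_0}\neq0$. Then $\overline{\Omega_0}gu\neq0$ for some
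$g\in\Gamma$ of length less than $d$. As $\overline\Delta$ is invertible, the
vector $u'=Q_2\overline\Delta^{\,l}\,\overline{\Omega_0}\,gu$ has the required
properties.
\end{proof}

\subsection{Completing the proof}

We extend $\langle\cdot,\cdot\rangle$ bilinearly to $\C^d$. To each
$\xi\in\R^d$ we attach the character
\[
\chi_\xi(Y)=\Re\langle\xi,\overline Yu'\rangle\mod1,
\]
and we write $\tau(\xi)=\tau(\chi_\xi)$. This is a Borel function. For a word
$\gamma$, we have $\chi_\xi\gamma=\chi_{\overline\gamma^\top\xi}$.

\begin{lem}\label{lemma:bounded}
There is $R_0$, depending on $S$ and $u$, such that $\tau(\xi)=\infty$ implies
$|\langle\xi,u'\rangle|\le R_0$.
\end{lem}

\begin{proof}
Suppose that $\tau(\xi)=\infty$, and put
$t_j=\langle\xi,\overline y^{\,j}u'\rangle\in\R$. Expanding $1$ in the basis
$\alpha_1,\ldots,\alpha_D$, we see that
$\|t_j\|_\T\le CN(\chi_\xi y^j)\le C2^{-j}$. Let
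$s_j=\max(|t_j|,\ldots,|t_{j+d-1}|)$. By \eqref{equation:ybar} and the
Cayley--Hamilton theorem, we have $s_j\to0$ and $s_j\le Bs_{j+1}$, where $B\ge1$
depends only on $\overline y$.

Choose $j_0$ with $C2^{-j_0}\le1/(2B)$. If $j\ge j_0$ and $s_{j+1}\le1/(2B)$,
then $s_j\le1/2$. Hence $|t_i|=\|t_i\|_\T$ for $j\le i<j+d$, and so
$s_j\le1/(2B)$. By downward induction from a large value of $j$, we get
$s_{j_0}\le1$. Therefore $|t_0|\le B^{j_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:technical}]
Denote by $\e$ the expression in parentheses in the statement. If $g\in\Gamma$
has length at most $l$, then
\begin{equation}\label{equation:words}
\|m^g-m\|_\TV\le l\e,\qquad
\int\|\langle\xi,gu\rangle\|_\T\,dm(\xi)\le(l+1)\e.
\end{equation}
Write $a_0=m(\{\tau=0\})$ and $a=m(\{0<\tau<\infty\})$. If $\tau(\xi)=0$, then
$\|\chi_\xi(Y)\|_\T>\e_1$ for some $Y\in\cE$. So $a_0\le C\e$ by Lemma
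\ref{lemma:Capelli}, \eqref{equation:words} and Markov's inequality.

Consider the following sets of pairs $(\xi,\gamma)$:
\[
U_1=\{\tau(\overline\gamma^\top\xi)<\tau(\xi)<\infty\},\qquad
U_2=\{\tau(\xi)<\tau(\overline\gamma^\top\xi)<\infty\}.
\]
Proposition \ref{proposition:descent} gives $(m\times\beta)(U_1)\ge3a/4$. The
involution $(\xi,\gamma)\mapsto(\overline\gamma^\top\xi,\gamma^{-1})$ exchanges
$U_1$ and $U_2$. It changes $m\times\beta$ by at most $C\e$ in total variation,
by \eqref{equation:words} and the symmetry of $\beta$. Hence
$(m\times\beta)(U_2)\ge3a/4-C\e$. The two sets are disjoint, and
$\tau(\xi)<\infty$ on both. Thus
\[
\frac{3a}2-C\e\le a+a_0,
\]
and so $m(\{\tau<\infty\})\le C\e$.

By Lemma \ref{lemma:bounded}, we have
$m(\{|\langle\xi,u'\rangle|>R_0\})\le C\e$. By \eqref{equation:words}, a bound
of the same form holds for $gu'$ in place of $u'$, if $g$ has length less
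than $d$. We can choose $d$ such vectors that form a basis of $\R^d$, and the
theorem follows.
\end{proof}

\section{Smooth densities}\label{section:smooth}

\begin{proof}[Proof of Theorem \ref{theorem:affine}]
The affine group acts unitarily on $L^2(\R^d)$ by
\[
\rho(\kappa)F(\xi)=|\det A|^{1/2}e(\langle\xi,v\rangle)F(A^\top\xi),
\qquad\kappa(x)=Ax+v.
\]
Put $s=n+d$ and $\eta=cp/(L^2(n+1))$. For $\delta>0$, define
\[
\omega(\xi)=(1+|\xi|)^s(1+\delta|\xi|)^{-s-d},\qquad F=\omega\wh\nu.
\]
Then $F$ is a non-zero element of $L^2(\R^d)$. By \eqref{equation:stationary},
\[
F=\sum_ip_i\,\phi_i\cdot\rho(\kappa_i)F,\qquad
\phi_i(\xi)=|\det A_i|^{-1/2}\frac{\omega(\xi)}{\omega(A_i^\top\xi)}.
\]
We have $|\log\phi_i|\le(2s+2d)\eta$, so $|\phi_i-1|\le Ccp/L^2$ if $c\le1$.
Therefore
\[
\sum_ip_i\|\rho(\kappa_i)F-F\|_2^2
=2\Re\Big\langle F-\sum_ip_i\rho(\kappa_i)F,F\Big\rangle
\le\frac{Ccp}{L^2}\|F\|_2^2.
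\]
It follows that $\|\rho(\kappa_i)F-F\|_2\le(C\sqrt c/L)\|F\|_2$ for every $i$.

Let $m$ be the probability measure with density $|F|^2/\|F\|_2^2$. It is the
image under $A_i^\top$ of the measure with density
$|\rho(\kappa_i)F|^2/\|F\|_2^2$. Hence $\|m^{A_i}-m\|_\TV\le C\sqrt c$. If the
translation by $u\neq0$ is a product of at most $L$ of the $\kappa_i^{\pm1}$,
then the triangle inequality gives
\[
\int\|\langle\xi,u\rangle\|_\T\,dm
\le\Big(\int|e(\langle\xi,u\rangle)-1|^2\,dm\Big)^{1/2}\le C\sqrt c.
\]
If $c$ is small enough in terms of $d$, then Theorem \ref{theorem:technical}
applies to $S=\{A_1,\ldots,A_k\}$ and yields $m(\{|\xi|\le R\})\ge1/2$. Thus
\[
\|F\|_2^2\le2\int_{|\xi|\le R}(1+|\xi|)^{2s}\,d\xi.
\]
The radius $R$ does not depend on $\delta$. Letting $\delta\to0$, we find that
$(1+|\xi|)^{n+d}\wh\nu\in L^2$. By the Cauchy--Schwarz inequality,
$(1+|\xi|)^n\wh\nu$ is integrable, so $\nu$ has a density of class $C^n$.
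\end{proof}

Suppose now that the $\kappa_i$ are similarities without a common fixed point,
and that $h\neq\mathrm{id}$ is an element of the group they generate whose
rotation part is trivial. Either $h$ is a translation, or it is a homothety with
a unique fixed point. In the second case, some $\kappa_i$ moves that point, so
$h\kappa_i\neq\kappa_ih$. These two maps have the same linear part, and hence
$[h,\kappa_i]$ is a non-zero translation. This justifies the remark after
Corollary \ref{corollary:Bernoulli}.

\begin{proof}[Proof of Theorem \ref{theorem:selfsimilar}]
Since $d\ge3$, a dense subgroup of $\SO(d)$ is irreducible and not virtually
solvable, so the linear parts form an admissible set. Choose $j$ with
$\theta_j=\theta_1^{-1}$. Then $h=\kappa_1\kappa_j$ is a homothety with ratio
less than $1$. By the previous paragraph, Theorem \ref{theorem:affine} applies
with $L=6$.
\end{proof}

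\section{Fourier decay}\label{section:decay}

In this section we prove Theorem \ref{theorem:decay}. Its last assertion follows
from the first, applied to the maps $h\kappa_i$ and $\kappa_ih$ found above. The
constants $c,C$ may now depend on the maps and the weights, but not on the
parameters $r$ and $\varrho$ introduced below.

The determinants are no longer close to $1$, so we cannot work in $L^2(\R^d)$.
Instead, we use a high power of $|\wh\nu|$, which concentrates near a lattice,
and we count lattice points. This is in the spirit of the Erd\H os--Kahane
argument \cite{PSS}.

By assumption, two maps in the semigroup have the same linear part and differ by
a non-zero vector. Composing them on the left with other maps and using
irreducibility, we obtain $d$ such pairs whose differences $u_1,\ldots,u_d$ form
a basis. The measure $\nu$ is also stationary for any convex combination of
iterates of the system. So we may assume that these pairs, as well as the
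original maps, are among the $\kappa_i$. Let $S$ be the set of linear parts, and
let $\cL$ be the lattice of all $\xi$ with $\langle\xi,u_j\rangle\in\Z$ for
every $j$.

Grouping the terms of \eqref{equation:stationary}, we write
\[
\wh\nu(\xi)=\sum_{A\in S}p_A\phi_A(\xi)\wh\nu(A^\top\xi),
\]
where $p_A$ is the total weight of the maps with linear part $A$, and
$|\phi_A|\le1$. For the linear part of the $j$th pair, we have
$|\phi_A(\xi)|\le1-c\|\langle\xi,u_j\rangle\|_\T^2$. Hence
$\sum p_A|\phi_A(\xi)|\le1-c\dist(\xi,\cL)^2$. For $t>1$, H\"older's inequality
gives
\[
|\wh\nu(\xi)|^t\le\big(1-c\dist(\xi,\cL)^2\big)^{t-1}
\sum_Ap_A|\wh\nu(A^\top\xi)|^t.
\]

Let $r>0$ be small. Choose $t$ so large that $(1-cr^2)^{t-1}\le r$, and choose
$s>0$ so small that $\|A^{-1}\|^s\le1+r$ for all $A\in S$. For $\varrho>1$, put
\[
G(\xi)=(1+|\xi|)^s\,|\wh\nu(\xi)|^t\,\mathbf 1_{\{|\xi|\le\varrho\}}.
\]
It suffices to bound $G$ uniformly in $\varrho$ for one value of $r$, since this
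gives the theorem with $\delta=s/t$. As $|A^\top\xi|\le|\xi|$, we have
\begin{equation}\label{equation:G}
G(\xi)\le(1+r)\sum_Ap_AG(A^\top\xi),
\end{equation}
with an additional factor $r$ on the right if $\dist(\xi,\cL)\ge r$.

For $\ell\in\cL$, let $V_\ell$ be its closed Voronoi cell, and define
\[
a(\ell)=\sup_{B(\ell,r)}G,\qquad b(\ell)=\sup_{V_\ell\setminus B(\ell,r)}G.
\]
These functions on $\cL$ are finitely supported, and $a(0)\ge1$. For each
$A\in S$, every set $A^\top V_\ell$ meets at most $C$ cells, and every cell
meets at most $C$ of these sets. So the stronger form of \eqref{equation:G}
gives $\|b\|_2\le Cr(\|a\|_2+\|b\|_2)$. For small $r$, this implies
\begin{equation}\label{equation:b}
\|b\|_2\le Cr\|a\|_2.
\end{equation}

Let $\sigma_A(\ell)$ be the point of $\cL$ within distance $2r$ of $A^\top\ell$,
if there is one. For small $r$, this is a well defined injective map on a subset
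of $\cL$. Put $a_A(\ell)=a(\sigma_A(\ell))$ on that subset and $a_A(\ell)=0$
elsewhere. Then $\|a_A\|_2\le\|a\|_2$. By \eqref{equation:G} and
\eqref{equation:b},
\[
a\le(1+r)\sum_Ap_Aa_A+b',\qquad\|b'\|_2\le C\|b\|_2\le Cr\|a\|_2.
\]
Taking the inner product with $a$, we get
$\sum p_A\langle a_A,a\rangle\ge(1-Cr)\|a\|_2^2$. Hence
\begin{equation}\label{equation:a}
\|a_A-a\|_2^2\le Cr\|a\|_2^2\qquad\text{for all }A\in S.
\end{equation}

We now pass from $\cL$ back to $\R^d$. Let $\mu_r$ be the probability measure
on $\{r^{1/2}\le|\xi|\le r^{1/4}\}$ with density proportional to $|\xi|^{-d}$.
Each $A\in S$ is a similarity, so $\|\mu_r^A-\mu_r\|_\TV\to0$ as $r\to0$. A
translation by a vector of length at most $2r$ also changes $\mu_r$ by $o(1)$ in
total variation. Put
\[
m=\|a\|_2^{-2}\sum_{\ell\in\cL}a(\ell)^2\,\delta_\ell*\mu_r.
\]
By these two facts and \eqref{equation:a}, the measure $m^A$ differs by $o(1)$
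from
\[
\|a\|_2^{-2}\sum_\ell a(\sigma_A(\ell))^2\,\delta_{\sigma_A(\ell)}*\mu_r.
\]
The latter is dominated by $m$, because $\sigma_A$ is injective, and it has mass
$1-o(1)$. So $\|m^A-m\|_\TV\to0$ as $r\to0$, uniformly in $\varrho$. In
addition, $\|\langle\xi,u_1\rangle\|_\T\le r^{1/4}|u_1|$ on the support of $m$.

We fix $r$ so small that Theorem \ref{theorem:technical} gives
$m(\{|\xi|\le R\})\ge1/2$, where $R=R(S,u_1)$. Then
\[
\|a\|_2^2\le2\sum_{|\ell|\le R+1}a(\ell)^2,
\]
and the right side is bounded independently of $\varrho$. By
\eqref{equation:b}, so is $\sup G$. This proves Theorem \ref{theorem:decay}.
\qed

\end{document}
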